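\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bbm,titlesec}
\titleformat{\section}{\normalfont\fillast\scshape}{\thesection.}{.5em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.5em}{}[.]
\renewcommand\labelenumi{(\textit{\roman{enumi}})}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\JW}{JW}
\newcommand{\HomG}{\Hom^{\Gamma}}
\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\D}{\mathscr{H}}
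\newcommand{\Da}{{}^I\!\mathscr{H}}
\newcommand{\Kb}{\mathcal{K}^{\mathrm{b}}}
\newcommand{\DC}{\mathrm{D}^{\mathrm{b}}\mathrm{Coh}}
\newcommand{\un}{\mathbbm{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Wf}{W_{\mathrm{f}}}
\newcommand{\Sf}{S_{\mathrm{f}}}
\newcommand{\uw}{\underline{w}}
\newcommand{\uu}{\underline{u}}
\newcommand{\ux}{\underline{x}}
\newcommand{\uy}{\underline{y}}
\newcommand{\us}{\underline{\mathbf{s}}}
\newcommand{\ut}{\underline{\mathbf{t}}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\da}{\mathsf{a}}
\newcommand{\db}{\mathsf{b}}
\newcommand{\dc}{\mathsf{c}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}

\title{\Large\textbf{Wakimoto sheaves and Steinberg varieties\\ with unequal parameters}}
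\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a graded form of Bezrukavnikov's equivalence for affine Hecke algebras with unequal parameters. For every irreducible affine Weyl group, with all parameters independent, we identify the homotopy category of the multigraded Hecke category with a monoidal category of coherent sheaves on a Steinberg variety. This categorifies the $K$-theoretic realizations of Kato and Antor, and turns Wakimoto sheaves into line bundles. We then express the extension groups between antispherical Wakimoto sheaves, in all types, as cohomology groups of a Borel subgroup.
\end{abstract}

\section{Introduction}

An affine Hecke algebra has two presentations. The Coxeter presentation is categorified by the Hecke category $\D$ of Soergel and Elias--Williamson \cite{EW}. The Bernstein presentation exhibits a lattice of commuting elements, and these lift to complexes $\Theta_\lambda$ in $\Kb(\D)$, the \emph{Wakimoto sheaves}. Maltoni \cite{Mal} proposed to categorify the second presentation by finding the morphisms between these complexes. He computed them in type $\tilde A_1$, over fields of characteristic zero and, for arbitrary coefficients, in the antispherical category.

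For the algebra with one parameter, the Bernstein presentation is explained by a theorem of Kazhdan--Lusztig and Ginzburg \cite{KL,CG}: the algebra is the equivariant $K$-theory of the Steinberg variety, and the lattice consists of line bundles. In this paper we prove the corresponding statement for $\Kb(\D)$. We do so in all types and with \emph{unequal parameters}, which are the ones needed for general $p$-adic groups.

\subsection{Unequal parameters}
Both sides of the desired equivalence have been found before. Kato \cite{Kato} realized the algebra of type $\tilde C_n$, with its three parameters, by replacing the adjoint representation of $\mathrm{Sp}_{2n}$ with an \emph{exotic} one. Antor \cite{Antor} realized the algebras with two parameters in characteristic $2$ or $3$, where the short roots generate an ideal of the Lie algebra. On the other side, Antor and Elias \cite{AE} showed that in these same characteristics the Hecke category admits extra gradings, with which it categorifies the algebras with unequal parameters. To our knowledge these constructions have so far been matched only through their Grothendieck rings.

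\subsection{Equal parameters}
With one parameter there are many equivalences of this kind. In characteristic zero they are due to Arkhipov--Bezrukavnikov \cite{AB} and Bezrukavnikov \cite{Bez}, and Dodd \cite{Dodd} gave a version with Soergel bimodules. Achar--Rider \cite{AR} and Mautner--Riche \cite{MR} treated the spherical module in good characteristic. Bezrukavnikov and Riche \cite{BR} proved a completed, ungraded monoidal equivalence in characteristic above (essentially) the Coxeter number. These works rely on the geometric Satake equivalence, on regular centralizers or on localization theory. Unequal parameters occur only in bad characteristic, and we use none of these tools.

\subsection{Results}
Let $G\supset B\supset T$ be a split simple group over $\kk$ with a Borel subgroup and a maximal torus, and let $W=\Wf\ltimes X^*(T)$. Let $V$ be one of the representations of \S\,\ref{ss_cases}. The main examples are in Table \ref{tab}, where $\g$ is the Lie algebra of the simply connected cover and $\g_{\mathrm{sh}}$ is the ideal generated by the short root spaces.

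\begin{table}[h]
\[
\begin{array}{|c|c|c|c|c|}
\hline
W&\text{parameters}&G&V&\kk\\ \hline
\text{any}&1&\text{adjoint}&\mathrm{Lie}(G)^*\text{ or }\g&\ZZ\text{, or any field}\\
\tilde B_n&2&\mathrm{PSp}_{2n}&\g_{\mathrm{sh}}\oplus\g/\g_{\mathrm{sh}}&\text{characteristic }2\\
\tilde F_4&2&F_4&\g_{\mathrm{sh}}\oplus\g/\g_{\mathrm{sh}}&\text{characteristic }2\\
\tilde G_2&2&G_2&\g_{\mathrm{sh}}\oplus\g/\g_{\mathrm{sh}}&\text{characteristic }3\\
\tilde C_n&3\ (2\text{ if }n=1)&\mathrm{Sp}_{2n}&\kk^{2n}\oplus\kk^{2n}\oplus\Lambda^2\kk^{2n}&\text{characteristic }2\\ \hline
\end{array}
\]
\caption{Affine Weyl groups and the corresponding representations.}\label{tab}
\end{table}

A torus $\TT$ rescales the summands of $V$. The zero weight space $\hh$ of $V$ is a realization of $W$, and its Hecke category $\D$ is graded by the characters of $\TT$. Let $V^+$ be the sum of $\hh$ and the positive weight spaces, and put
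\[
X=G\times^BV^+,\qquad Z=X\times_VX\quad\text{(derived fiber product)}.
\]
Our main result is the following (see Theorem \ref{thm_main}).

\begin{thm}
There is an equivalence of monoidal triangulated categories
\[
\Kb(\D)\;\simeq\;\DC^{G\times\TT}(Z)
\]
which sends the Wakimoto sheaf $\Theta_\lambda$ to the line bundle of weight $\lambda$ on the diagonal.
\end{thm}

In particular we obtain central objects with Wakimoto filtrations for all parameters (Corollary \ref{cor_central}). We also obtain a formula for the extension groups in the antispherical category. Here we state it for $G$ adjoint. Theorem \ref{thm_anti} includes the last row of the table, where the degrees are shifted.

\begin{thm}
Summing over all grading shifts $\gamma$, we have
\[
\bigoplus_\gamma\Hom\big({}^I\Theta_\lambda,{}^I\Theta_\mu(\gamma)[i]\big)\cong
\bigoplus_{j\ge0}H^{i-2j}\big(B,\,S^j(V/V^+)\otimes\kk_{\mu-\lambda}\big).
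\]
\end{thm}

In type $\tilde A_1$ the right hand side is computed by the complexes with binomial coefficients found in \cite{Mal}. We treat only realizations on which the translations act trivially. So loop rotation is not covered, nor are the deformed Cartan matrices of type $\tilde A$, which \cite{Mal} allows in rank one.

The overall plan is Soergel's, as in \cite{Dodd,MR,BR}: find Bott--Samelson objects with no higher extensions, and compare them with bimodules. There are two new ingredients. In \S\,\ref{s_rec} we prove that the one color relations, the braid relations up to isomorphism and the Rouquier formula already characterize the Hecke category. Hence no relation with two or three colors has to be checked in geometry. In \S\,\ref{s_st} we obtain the braid relations and the Rouquier formula together from one estimate on torus weights, in the style of \cite{Tel}. The kernels attached to simple reflections are modeled on those of \cite{Riche,BRbraid}.

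\section{Setup}

Throughout, $\kk$ is a principal ideal domain, possibly a field. We write monoidal products by juxtaposition.

\subsection{Graded realizations}
Let $(W,S)$ be a Coxeter system with all $m_{st}\in\{2,3,4,6,\infty\}$. Words in $S$ are underlined, and $\us_k=sts\cdots$ and $\ut_k=tst\cdots$ are the alternating words of length $k$. Fix a lattice $\Gamma$ with a homomorphism $\Gamma\to\mathbb Q$, called \emph{total degree}. Fix \emph{parameters} $q_s\in\Gamma$ of total degree $1$, equal on conjugate reflections. For $w\in W$, let $q_w$ be the sum of the parameters along a reduced word.

\begin{dfn}
A \emph{graded realization} is a free $\Gamma$-graded $\kk$-module $\hh$ of finite rank, with $\hh^*$ in total degree $1$, together with elements $\alpha_s\in\hh^*$ of degree $q_s$ and $\alpha_s^\vee\in\hh$ of degree $-q_s$, such that $\langle\alpha_s,\alpha_s^\vee\rangle=2$. We require that $\langle\alpha_s,\alpha_t^\vee\rangle$ and $\langle\alpha_t,\alpha_s^\vee\rangle$ are both $0$ if $m_{st}=2$, are both $-1$ if $m_{st}=3$, and have product $m_{st}/2$ if $m_{st}=4,6$.
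\end{dfn}

Notice that $q_s\ne q_t$ forces both pairings to vanish, which explains the characteristics in Table \ref{tab}. Let $R=S(\hh^*)$. For $f\in\hh^*$ put $\partial_sf=\langle f,\alpha_s^\vee\rangle$ and $s(f)=f-\alpha_s\partial_sf$. Extend $s$ to a ring automorphism of $R$, and $\partial_s$ by the rule $\partial_s(fg)=\partial_s(f)g+s(f)\partial_s(g)$.

\subsection{One color relations}\label{ss_one}
Consider an additive $\kk$-linear monoidal category with shifts $M(\gamma)=M\,\un(\gamma)$, for $\gamma\in\Gamma$, such that the spaces
\[
\HomG(M,N)=\bigoplus_\gamma\Hom(M,N(\gamma))
\]
form a graded monoidal category. Suppose given a graded ring map $R\to\HomG(\un,\un)$. An object $M$ with morphisms
\[
\epsilon\colon M\to\un,\quad \eta\colon\un\to M(q_s),\quad \sd\colon M\to MM,\quad \sm\colon MM\to M(-q_s)
\]
satisfies the \emph{one color relations} for $s$ if:
\begin{itemize}
\item[(O1)] these are the counit, unit, coproduct and product of a Frobenius object;
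\item[(O2)] $\epsilon\eta=\alpha_s$, and $\id_M\cdot f=s(f)\cdot\id_M+\partial_s(f)\cdot\eta\epsilon$ for $f\in\hh^*$ (hence for $f\in R$);
\item[(O3)] the sequence $0\to M\xrightarrow{\sd}MM\xrightarrow{\sm}M(-q_s)\to0$ is split exact.
\end{itemize}
We call $\epsilon$ and $\eta$ \emph{dots}. The cup $\sd\eta$ and the cap $\epsilon\sm$ give an adjunction $\Hom(NM,N')=\Hom(N,N'M(q_s))$. By (O3) we have an isomorphism
\begin{equation}\label{eq_split}
(\epsilon\otimes\id,\ \sm)\colon MM\xrightarrow{\ \sim\ }M\oplus M(-q_s),
\end{equation}
with inverse $(\sd,\ \eta\otimes\id-\alpha_s\sd)$. Composing both sides with it, one checks that
\begin{equation}\label{eq_star}
\sd\eta\epsilon=\id\otimes\eta-\eta\otimes\id+\alpha_s\,\sd .
\end{equation}

Given such an object for each $s$, a \emph{plain diagram} is a formal composite of these four maps and of polynomials, tensored with identities. The relations reduce every plain diagram to a combination of forests attached to the boundary, with polynomials on the left \cite[\S5]{Elias}. A forest with $b$ components and a source word of length $l$ has total degree $b-l$. If two colors occur and the color changes $2j$ times around the boundary, then $b\ge j+1$. Equality holds exactly for the deformation retracts of the two-colored crossingless matchings.

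In particular the two-colored Temperley--Lieb algebra on $m-1$ strands acts on the object attached to $\us_m$. Each generator $\mathsf u_i$ acts by a map to the object attached to $\us_{m-2}$, followed by a map of total degree $1$. For $m=m_{st}<\infty$ this algebra contains a unique \emph{Jones--Wenzl} element $\JW$ which is killed by all the $\mathsf u_i$ and is congruent to $1$ modulo them \cite{Elias,Hazi}.

\subsection{The Hecke category}\label{ss_hecke}
Let $B_s$ be the free left $R$-module on $1_s$ and $c_s$, of degrees $0$ and $q_s$, with right action $1_sf=s(f)1_s+\partial_s(f)c_s$ and $c_sf=fc_s$. It satisfies the one color relations, with
\begin{gather*}
\epsilon(1_s)=1,\qquad \eta(1)=c_s,\qquad \sd(1_s)=1_s\otimes1_s,\qquad \sm(1_s\otimes1_s)=0,
\end{gather*}
the other values being dictated by (O1), (O2) and \eqref{eq_star}. Suppose that some $\delta\in\hh^*$ has $\partial_s\delta=1$, and let $R^s$ be the subring generated by $\ker\alpha_s^\vee$ and $\delta\,s(\delta)$. Then $R=R^s\oplus R^s\delta$, and $B_s=R\otimes_{R^s}R$ is the usual bimodule of the Frobenius extension with trace $\partial_s$.

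For a word $\uw$, let $B_{\uw}$ be the corresponding product and $1_{\uw}$ the product of the vectors $1_s$. For a set $J$ of positions, let $\eta_J$ be the diagram from $\uw\setminus J$ to $\uw$ with a dot at each position in $J$. The vectors $c_J=\eta_J(1_{\uw\setminus J})$ form a left basis of $B_{\uw}$.

For $m=m_{st}<\infty$, the $2m$-valent vertex is a bimodule map $\varphi_{st}\colon B_{\us_m}\to B_{\ut_m}$ with the following properties \cite{Elias,EW,EWloc,Abe2}:
\begin{itemize}
\item[(V1)] it sends $1_{\us_m}$ to $1_{\ut_m}$;
\item[(V2)] rotating it by one strand, with a cup and a cap, gives $\varphi_{ts}$;
\item[(V3)] $(\epsilon\otimes\id)\varphi_{st}=(\id\otimes\epsilon)\JW$, as maps $B_{\us_m}\to B_{\us_{m-1}}$.
\end{itemize}
The references assume Demazure surjectivity, and the general case follows. Indeed, adjoin to $\hh^*$ free generators $\hat\alpha_s$ and $\hat\delta_s$, with $\partial_t\hat\alpha_s=\partial_t\alpha_s$ and with $\partial_t\hat\delta_s$ equal to $1$ for $t=s$ and to $0$ otherwise. With the $\hat\alpha_s$ as roots, this realization is Demazure surjective. By (V1)--(V3) the matrix of its vertex in the bases $c_J$ involves no $\hat\delta_s$. So we may forbid the $\hat\delta_s$ and set $\hat\alpha_s=\alpha_s$.

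The Temperley--Lieb algebra is $\Gamma$-graded, so $\JW$ has degree zero by uniqueness. The same then holds for $\varphi_{st}$, which is determined by (V1)--(V3). This homogeneity was discovered by Antor and Elias \cite{AE}.

\begin{dfn}
Let $\D_{\mathrm{BS}}$ be the graded monoidal category with objects $B_{\uw}$, whose morphisms are the bimodule maps generated by plain diagrams and the $\varphi_{st}$. The \emph{Hecke category} $\D$ is its envelope under shifts, sums and summands.
\end{dfn}

Under Demazure surjectivity this is the diagrammatic category of \cite{EW}, with the grading of \cite{AE}, because the functor from diagrams to bimodules is faithful \cite{Abe1,Abe2}. Otherwise it is the subquotient of a diagrammatic category described above.

\subsection{Rouquier complexes}
Suppose that objects $\cB_s$ of a stable monoidal category, for instance $\Kb(\D)$, satisfy the one color relations. Define $\Delta_s$ and $\nabla_s$ by triangles
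\[
\Delta_s\to\cB_s\xrightarrow{\epsilon}\un,\qquad \un(-q_s)\xrightarrow{\eta}\cB_s\to\nabla_s.
\]

\begin{lem}\label{lem_inv}
We have $\nabla_s\cB_s\cong\cB_s\cong\cB_s\nabla_s$ and $\Delta_s\nabla_s\cong\un(-q_s)\cong\nabla_s\Delta_s$.
\end{lem}
\begin{proof}
The map $\eta\otimes\id$ is a section of $\sm$, so its cone is $\cB_s$ by (O3). By \eqref{eq_split}, the map $\sm$ identifies the fiber $\Delta_s\cB_s$ of $\epsilon\otimes\id$ with $\cB_s(-q_s)$. It carries $\id\otimes\eta$ to the canonical map $\Delta_s(-q_s)\to\cB_s(-q_s)$, whose cone is $\un(-q_s)$. The other two statements are symmetric.
\end{proof}

When the $\Delta_s$ satisfy the braid relations up to isomorphism, we write $\Delta_w$ and $\nabla_w$ for the products along a reduced word. Then $\nabla_w\cong\Delta_{w^{-1}}^{-1}(-q_w)$.

\subsection{The adjoint and the exotic case}\label{ss_cases}
The roots of $B$ are the positive ones, and $\beta_s$ is the simple root attached to $s\in\Sf$. In both cases below $W=\Wf\ltimes X^*(T)$ is a Coxeter group with $S=\Sf\cup\{s_0\}$, where $s_0=t_\vartheta s_\vartheta$ for a certain weight $\vartheta$. Let $\TT$ be the split torus with character group $\Gamma$. We also specify a homomorphism $\sigma\colon\Gamma\to\ZZ$.

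\medskip\noindent\emph{The adjoint case.}
Let $G$ be simple and adjoint, with largest bond $r\in\{1,2,3\}$, and let $\vartheta$ be the dominant short root (all roots are short if $r=1$). Let $\mathbb O=\ZZ[\sx,\sy]/(\sx\sy-r)$, and take a Chevalley basis $E_\beta,H_\beta$ of the Lie algebra over its fraction field. With $n_\beta=1$ for short roots and $n_\beta=\sx$ for long roots, put
\[
v_\beta=n_\beta E_\beta,\qquad\alpha_\beta^\vee=n_\beta H_\beta,\qquad\alpha_\beta=\beta/n_\beta.
\]
All pairings $\langle\alpha_\beta,\alpha_{\beta'}^\vee\rangle$ lie in $\mathbb O$, and those of the multiple bond are $-\sx$ and $-\sy$. Let $V'$ be the $\mathbb O$-span of the $v_\beta$ and the $\alpha^\vee_\beta$. Let $V''\supset V'$ be the span of the $v_\beta$ and of the $h$ in the Cartan subalgebra with all $\alpha_\beta(h)\in\mathbb O$.

Each positive divided power of $\mathrm{ad}\,E_\beta$ maps $V''$ into $V'$. The only coefficients in question go from a short root vector to a long one. They are integer multiples of $r/\sx=\sy$, as one sees on the root strings (long, short, long) and (long, short, short, long). Hence $G$ preserves both lattices and acts trivially on $V''/V'$.

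Now fix $\sx,\sy\in\kk$ with $\sx\sy=r$, parameters $q_s\in2\Gamma$, and a graded realization $\hh$ of $\Wf$ with this Cartan matrix. Assume that each $\partial_s\colon\hh^*\to\kk$ is onto. Let $V=\hh\oplus\bigoplus\kk v_\beta$. The simple coroots and roots give a factorization $V'_\kk\xrightarrow{j}V\xrightarrow{i}V''_\kk$, and $g\mapsto1+j(g-1)i$ is an action of $G$ on $V$. We give the linear form dual to $v_\beta$ the degree $q_\beta$, the parameter of a simple root of the same length. The action preserves degrees: the coefficients linking different root lengths are multiples of $\sx$ or $\sy$, which vanish if the two parameters differ. Finally put
\[
\alpha_{s_0}=-\alpha_\vartheta,\qquad\alpha_{s_0}^\vee=-\alpha_\vartheta^\vee,\qquad q_{s_0}=q_\vartheta,\qquad\sigma=0.
\]

\begin{exa}
Let $\hh$ be free on the simple coroots. For $(\sx,\sy)=(r,1)$ we get $V=\mathrm{Lie}(G)^*$ and the usual realization attached to the loop group of the dual group. For $(1,r)$ we get $V=\g$. For $(0,0)$, in characteristic $r$, we get $\g_{\mathrm{sh}}\oplus\g/\g_{\mathrm{sh}}$, as in \cite{Antor}. A degeneration of this kind appears for type $C$ in \cite{Kato2}.
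\end{exa}

\noindent\emph{The exotic case.}
Let $\kk$ be a field of characteristic $2$. Let $G=\mathrm{Sp}_{2n}$, with weights $\pm e_i$ on $\kk^{2n}$, simple roots $e_i-e_{i+1}$ and $2e_n$, and $\vartheta=e_1$. Following Kato, but keeping the whole exterior square, we take
\[
V=\kk^{2n}\oplus\kk^{2n}\oplus\Lambda^2\kk^{2n}.
\]
The linear forms on the three summands have degrees $\da,\db,\dc$, which form a basis of $\Gamma$ and have total degrees $1,0,1$. The zero weight space $\hh$ is the diagonal of $\mathfrak{gl}_n\subset\Lambda^2\kk^{2n}$. For $0<i<n$ we use the roots and coroots of $\mathfrak{gl}_n$, and for $s_0$ and $s_n$ we take them to be zero. Put
\[
q_{s_0}=\da-\db,\quad q_{s_i}=\dc,\quad q_{s_n}=\da+\db,\qquad\sigma(\da)=\sigma(\dc)=0,\quad\sigma(\db)=-1.
\]

In both cases some cocharacter of $\TT$ acts on $V$ by a nontrivial dilation.

\subsection{Wakimoto sheaves}
Define a linear map $\chi$ from the weight lattice to $\Gamma$ by $\chi(\lambda)=\frac12\sum_{\beta>0}\langle\lambda,\beta^\vee\rangle q_\beta$ in the adjoint case, and by $\chi(e_i)=\da+(n-i)\dc$ in the exotic case. Then $2\chi(\lambda)=q_{t_\lambda}$ for dominant $\lambda\in X^*(T)$. For $\lambda=\mu-\nu$, with $\mu,\nu\in X^*(T)$ dominant, the Wakimoto sheaf is
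\[
\Theta_\lambda=\Delta_{t_\mu}\Delta_{t_\nu}^{-1}(\chi(\lambda))\in\Kb(\D).
\]
The shift restores the normalization of \cite{Mal}. That $\Theta_\lambda$ is independent of choices, in our generality, will follow from Theorem \ref{thm_main}.

\section{Recognizing the Hecke category}\label{s_rec}

In this section $(W,S)$ and the graded realization are arbitrary.

\subsection{The criterion}
Let $\cC$ be an idempotent complete, $\kk$-linear, stable monoidal $\infty$-category, whose homotopy category has shifts as in \S\,\ref{ss_one}.

\begin{thm}\label{thm_rec}
Suppose that $\HomG(\un,\un)=R$, and that objects $\cB_s\in\cC$ satisfy the one color relations. Assume that:
\begin{enumerate}
\item the $\Delta_s$ satisfy the braid relations up to isomorphism;
\item $\HomG(\Delta_w,\un[i])=0$ unless $w=1$ and $i=0$.
\end{enumerate}
Then there is a fully faithful exact monoidal functor $\Kb(\D)\to\cC$ which respects shifts and sends $B_s$, with its structure maps, to $\cB_s$.
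\end{thm}

Condition (\textit{ii}) is the basic case of the Rouquier formula \cite{LW}. We will build the functor in the opposite direction, from the products $\cB_{\uw}$ to bimodules.

\subsection{Costandard filtrations}
Call an object \emph{$\nabla$-filtered} if it is an iterated extension of objects $\nabla_x(\gamma)$. For $y<ys$, Lemma \ref{lem_inv} gives $\nabla_{ys}\cB_s\cong\nabla_y\cB_s$, and we have a triangle
\begin{equation}\label{eq_tri}
\nabla_y(-q_s)\to\nabla_y\cB_s\to\nabla_{ys}.
\end{equation}
So $\nabla$-filtered objects are stable under multiplication by $\cB_s$ on the right, and likewise on the left.

\begin{lem}\label{lem_free}
\begin{enumerate}
\item $\HomG(\cB_{\uw},\nabla_x[i])$ vanishes unless $i=0$ and $x$ is the product of a subword of $\uw$. It is a free left $R$-module, with finitely many generators, of total degrees $\le0$.
\item $\HomG(\cB_{\uw},\un)$ has a basis consisting of $\epsilon\otimes\dots\otimes\epsilon$ and of elements of negative total degree.
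\end{enumerate}
\end{lem}
\begin{proof}
For the empty word this is the hypothesis. Let $y<ys$ and $x\in\{y,ys\}$. By adjunction, \eqref{eq_tri} and induction, we get the vanishing for $\uw s$ when $i\neq0$, and an exact sequence
\[
0\to\HomG(\cB_{\uw},\nabla_y)\to\HomG(\cB_{\uw s},\nabla_x)\to\HomG(\cB_{\uw},\nabla_{ys})(q_s)\to0.
\]
The last term has generators of negative total degree. For $x=y=1$ the first map is $-\otimes\epsilon$. Both claims follow.
\end{proof}

Let $\mathscr B\subset\cC$ consist of the summands of sums of objects $\cB_{\uw}(\gamma)$. We use the universal property of $\Kb$: it is a symmetric monoidal left adjoint to the forgetful functor from stable to additive idempotent complete $\infty$-categories \cite[\S3]{LMRSW}. It gives an exact monoidal functor $\Kb(\mathscr B)\to\cC$. By Lemma \ref{lem_free} and adjunction there are no morphisms of nonzero cohomological degree between objects of $\mathscr B$, so this functor is fully faithful.

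For each ordered pair with $m=m_{st}<\infty$, we can therefore choose a homotopy equivalence $g_{st}\colon\nabla_{\us_m}\to\nabla_{\ut_m}$. Let $f_{st}\colon\cB_{\us_m}\to\cB_{\ut_m}$ be its component in cohomological degree zero. The canonical maps $p\colon\cB_{\ux}\to\nabla_{\ux}$ satisfy $pf_{st}=g_{st}p$. From now on a \emph{diagram} may contain the $f_{st}$, and we allow linear combinations.

\begin{lem}\label{lem_full}
Every element of $\HomG(\cB_{\uw},\cB_{\uu})$ is given by a diagram. If both words involve only $s$ and $t$, and their lengths add up to less than $2m_{st}$, a plain diagram suffices.
\end{lem}
\begin{proof}
We follow Libedinsky's construction of light leaves \cite{Lib}. We show by induction on $\uw$ that, for $\ux$ reduced, every map $\cB_{\uw}\to\nabla_{\ux}$ lifts along $p$ to a diagram. By adjunction, the case of empty $\ux$ gives the lemma. Since $pf_{st}=g_{st}p$, the claim depends only on the element $x$. It is clear for empty $\uw$.

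Assume it for $\uw$, and let $x\in\{y,ys\}$ with $y<ys$. By \eqref{eq_tri} and induction, every map $\cB_{\uw}\to\nabla_{\uy}\cB_s$ lifts to a diagram with target $\cB_{\uy s}$. By \eqref{eq_split}, maps to $\nabla_{\uy}\cB_s\cB_s$ lift as well. By adjunction, so do all maps from $\cB_{\uw s}$ to $\nabla_{\uy}$ and to $\nabla_{\uy}\cB_s$. The latter surject onto the maps to $\nabla_{\uy s}$, by Lemma \ref{lem_free}. This completes the induction.

In the case of two colors, the induction only meets pairs with $\ell(\uw)+\ell(x)<2m_{st}$. For such a pair either $x$ has a single reduced word, or $\ell(\uw)<\ell(x)$ and there are no nonzero maps. So no $f_{st}$ is needed.
\end{proof}

\subsection{Lowest vectors}
A plain diagram $D$ has a value $D_\cC$ in $\cC$ and a value $D_\D$ in bimodules. To compare them, consider the covariant functor
\[
\Sigma(M)=\Hom_R\big(\HomG(M,\un),R\big).
\]
By Lemma \ref{lem_free}, $\Sigma(\cB_{\uw})$ vanishes in negative total degrees. In total degree zero it is free over $\kk$ on the vector $\xi_{\uw}$ which $\epsilon\otimes\dots\otimes\epsilon$ sends to $1\in R=\Sigma(\un)$. Define left $R$-linear maps
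\[
\psi\colon B_{\uw}\to\Sigma(\cB_{\uw}),\qquad c_J\mapsto\eta_J(\xi_{\uw\setminus J}).
\]
We say that $D$ is \emph{compatible} if $\psi D_\D=\Sigma(D_\cC)\psi$.

\begin{lem}\label{lem_plain}
Plain diagrams are compatible. For such a diagram, $D_\cC=0$ implies $D_\D=0$.
\end{lem}
\begin{proof}
It is enough to test each generator, tensored with identities, on the vectors $c_J$. The dot $\eta$ is compatible by definition. Hence we may move past the generator all dots of $\eta_J$ which do not enter it, and assume that there are none.

First let $J$ be empty. The maps $\epsilon$ and $\sd$ have degree zero and intertwine the maps $\epsilon\otimes\dots\otimes\epsilon$. So they preserve the vectors $\xi$, as they preserve the vectors $1$. The map $\sm$ has negative degree and kills both. A polynomial in the leftmost region is compatible by linearity. By (O2), a polynomial $f$ to the right of the $j$-th strand equals $s(f)+\eta\circ\partial_s(f)\circ\epsilon$, where the new polynomials have only $j-1$ strands on their left. By induction on $j$, all polynomials are compatible.

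Now let a dot enter the generator. Then $\epsilon\eta$ is a polynomial, and $\sm$ with a dot is an identity. For $\sd\eta$, write the vector $1$ on which it acts as the image under $\epsilon$ of the vector $1$ of a longer word. Then \eqref{eq_star} reduces us to cases already treated.

For the last claim we may assume, using caps, that the target word is empty. There $\psi$ is the identity of $R$.
\end{proof}

\subsection{The two color vertex}
Let $m=m_{st}<\infty$. By (V2) and (V3), placing a dot on the $j$-th of the $2m$ strands of $\varphi_{st}$ gives the value of a plain diagram $D^j$, which is a rotation of $(\id\otimes\epsilon)\JW$.

\begin{lem}\label{lem_vertex}
There is $\kappa_{st}\in\kk$ such that, for every $j$, placing a dot on the $j$-th strand of $f_{st}$ gives $\kappa_{st}D^j_\cC$.
\end{lem}
\begin{proof}
Let $f\colon\cB_{\us_m}\to\cB_{\ut_m}$ be any map of total degree zero. By Lemma \ref{lem_full} and the count of components in \S\,\ref{ss_one}, nonzero maps $\cB_{\us_{m-2}}\to\cB_{\ut_m}$ have total degree at least $2$. Hence $f\mathsf u_i=0$ for all $i$, and $f=f\JW$. For the same reason, the map $(\epsilon\otimes\id)f\colon\cB_{\us_m}\to\cB_{\us_{m-1}}$ is a combination of forests with $m$ components. So it equals $(\id\otimes\epsilon)\tau$, with $\tau$ in the Temperley--Lieb algebra. Therefore
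\[
(\epsilon\otimes\id)f=(\id\otimes\epsilon)\,\tau\JW\ \in\ \kk\cdot(\id\otimes\epsilon)\JW.
\]
Applying this to the rotations of $f_{st}$, we obtain a scalar $\kappa_j$ for each strand.

Place dots on two adjacent strands $j$ and $j+1$. The two resulting expressions agree in $\cC$, hence in bimodules by Lemma \ref{lem_plain}. So $\kappa_j-\kappa_{j+1}$ kills $\varphi_{st}$ with these two dots. After a rotation both dots lie on the target, and this map is nonzero by (V1). As $\kk$ is a domain, $\kappa_j=\kappa_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rec}]
Extend $D\mapsto D_\D$ to all diagrams by sending $f_{st}$ to $\kappa_{st}\varphi_{st}$. This generator, tensored with identities, is compatible too. If a dot enters it, use Lemmas \ref{lem_vertex} and \ref{lem_plain}. On the vector $1$, both sides are multiples of $\xi$, so we may compare them after applying $\epsilon$ to an outgoing strand. Then the same two lemmas apply.

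As before, $D_\cC=0$ implies $D_\D=0$. By Lemma \ref{lem_full}, the rule $D_\cC\mapsto D_\D$ thus defines a monoidal functor $\VV\colon\mathscr B\to\D$. It remains to see that it is an equivalence.

Extend $\VV$ to complexes and put $H=H^0\VV$. The map $\eta\colon R\to B_s$ is injective, with cokernel free on $1_s$. So $\VV(\nabla_{\ux})$ has cohomology only in degree zero, and $H(\nabla_{\ux})$ is free on the image of $1_{\ux}$. The isomorphism $H(g_{st})$ sends this generator to $\kappa_{st}$ times the other one. Hence $\kappa_{st}$ is a unit and $\VV$ is full.

On $\nabla$-filtered objects, both $\HomG(\un,-)$ and $H$ turn triangles into short exact sequences. The natural map $\HomG(\un,N)\to H(N)$ is injective for $N=\nabla_x$, because its source vanishes for $x\neq1$. So it is injective for all $\nabla$-filtered $N$, in particular for $N=\cB_{\uw}$. By adjunction $\VV$ is faithful. Its image contains the $B_{\uw}(\gamma)$ and is closed under sums and summands.
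\end{proof}

\section{The Steinberg variety}\label{s_st}

We return to the two cases of \S\,\ref{ss_cases}, and verify the criterion for $\cC=\DC^{G\times\TT}(Z)$. All functors and fiber products are derived, and all sheaves are equivariant.

\subsection{Generalities}\label{ss_gen}
For quasi-projective schemes $X_1,X_2$ over $V$, quasi-coherent complexes on $X_1\times_VX_2$ are the same as continuous $V$-linear functors from complexes on $X_2$ to complexes on $X_1$ \cite{BFN}. By descent we may compose equivariant kernels and use the usual adjunctions between them. As $X$ is regular and proper over $V$, composition preserves $\cC$. The unit $\un$ is the structure sheaf of the diagonal. We write $\cL_\lambda$ for the line bundle attached to the $B$-module $\kk_\lambda$, and also for its direct image along the diagonal. The projection $V^+\to\hh$ identifies $R$ with the $G$-invariant functions on $X$.

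Let $\langle\gamma\rangle$ be the twist by a character of $\TT$, normalized so that a function of degree $\gamma$ is a map $\cO\to\cO\langle\gamma\rangle$. The shifts that we use in $\cC$ are
\[
(\gamma)=\langle\gamma\rangle[\sigma(\gamma)].
\]
Odd cohomological shifts occur only in characteristic $2$, so there are no Koszul signs and we are in the situation of \S\,\ref{ss_one}.

Suppose that a kernel $\Phi$, from $X$ to another scheme, has a left adjoint $\Phi^L$ and right adjoint $\Phi^L(q_s)$. Then the units and counits make $\Phi^L\Phi$ a Frobenius object. It satisfies (O3) as soon as the unit and counit
\begin{equation}\label{eq_frob}
\id\to\Phi\Phi^L\to\id(-q_s)
\end{equation}
form a triangle.

Let $\tilde G$ be the simply connected cover of $G$. The next two subsections apply equally to $\tilde G$. The category $\cC$ is the summand of the resulting category $\tilde\cC$ on which the kernel of $\tilde G\to G$ acts trivially.

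\subsection{Finite reflections}
Let $s\in\Sf$, with root $\beta=\beta_s$ and minimal parabolic subgroup $P$. The space $V^s=V^++sV^+$ is stable under $P$. Let $\pi\colon X\to X_s=G\times^PV^s$ be the natural map. Then $X$ is the zero locus, in the $\mathbb P^1$-bundle $G\times^BV^s$ over $X_s$, of a regular section of the bundle $\cN$ attached to $V^s/V^+$. We call $s$ \emph{special} if $s=s_n$ in the exotic case, and \emph{ordinary} otherwise. We have
\[
\cN=\begin{cases}\cL_{-\beta}\langle q_s\rangle&\text{if $s$ is ordinary,}\\
\cL_{-\beta/2}\langle\da\rangle\oplus\cL_{-\beta/2}\langle\db\rangle&\text{if $s$ is special.}\end{cases}
\]
The $\mathbb P^1$-bundle has relative canonical bundle $\cL_\beta$, so in both cases $\pi^!=\pi^*(q_s)$.

Push the Koszul resolution of $\cO_X$ forward to $X_s$. In the special case its middle term has degree $-1$ on the fibers and disappears. We get a triangle
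\begin{equation}\label{eq_trace}
\cO\to\pi_*\cO_X\xrightarrow{\mathrm{tr}}\cO(-q_s),
\end{equation}
where $\mathrm{tr}$ is the trace of Grothendieck duality. By the projection formula, \eqref{eq_frob} is a triangle for $\Phi=\pi_*$. We put $\cB_s=\pi^*\pi_*$. This is the structure sheaf of $Z_s=X\times_{X_s}X$, the derived zero locus of a section of $\cN$ on $\mathbb P=X\times_{G/P}G/B$. The map $\epsilon$ is restriction to the diagonal.

\begin{lem}\label{lem_rank1}
After rescaling $\mathrm{tr}$ by a unit of $\kk$, the object $\cB_s$ satisfies the one color relations. If $\langle\lambda,\beta^\vee\rangle=0$, then $\Delta_s\cL_\lambda\cong\cL_\lambda\Delta_s$. If $s$ is ordinary and $\langle\lambda,\beta^\vee\rangle=1$, then
\[
\Delta_s\,\cL_{s\lambda}\,\Delta_s\cong\cL_\lambda(-q_s).
\]
Moreover, for ordinary $s$, conjugation by $\Delta_s$ acts on $R$ by $s$.
\end{lem}
\begin{proof}
If $\langle\lambda,\beta^\vee\rangle=0$, then $\cL_\lambda$ is pulled back from $X_s$, so it commutes with $\cB_s$ and $\epsilon$. Of the relations, only (O2) remains. If $s$ is special, $\epsilon\eta$ is an extension of negative degree between sheaves, so it vanishes. Furthermore all of $R$ is pulled back from $X_s$, so its left and right actions on $\cB_s$ agree.

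Let $s$ be ordinary. By equivariance we may compute over the base point of $G/P$. Write $(v_+,h,v_-)$ for the components of $v\in V^s$ of weights $\beta,0,-\beta$. The root subgroup of $-\beta$ acts by
\[
(v_+,h,v_-)\mapsto\big(v_+,\ h+zv_+\alpha_s^\vee,\ v_--z\alpha_s(h)-z^2v_+\big).
\]
On the chart of $P/B$ with coordinate $z$, the last entry is the equation of $X$ and the middle entry is the map $X\to\hh$. Choose a homogeneous $\delta$ with $\partial_s\delta=1$. As a function on $X$, the product $\delta\,s(\delta)$ equals $(\delta\,s(\delta))(h)-v_+v_-$. So $R^s$ is pulled back from $X_s$.

The function $\mathrm{tr}(\delta)$ is $\TT$-invariant, hence constant. Where $v_+\ne0$, the module $\pi_*\cO_X$ has basis $1,z$, and so also $1,\delta$. By \eqref{eq_trace} the constant is a unit, and we make it $1$. Thus $\pi_*\cO_X=\cO_{X_s}\otimes_{R^s}R$ with $\mathrm{tr}=\partial_s$. It follows that $\cB_s(\cO_X)=\cO_X\otimes_RB_s$, and that $\epsilon$ and $\eta$ act on it as in \S\,\ref{ss_hecke}.

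Now place the first flag at $B$, so that $v_-=0$. We see that $Z_s$ is the divisor $z(\alpha_s(h)+zv_+)=0$ in $\mathbb P$. It is the sum of the diagonal and a second divisor $Z_s'$. In particular it is a classical scheme. So the identities (O2) are identities of functions on $X$ and on $Z_s$. They can be tested by applying the kernels to $\cO_X$, where they hold.

By (O2) for $f=\delta$, the map $\eta\epsilon$ is multiplication by $\alpha_s(h)+zv_+$ on our chart. Hence
\[
\nabla_s=\cO_{Z_s'},\qquad\Delta_s=\cO_{Z'_s}(-\mathrm{diag}).
\]
By (O2) again, $\id\cdot f=s(f)\cdot\id$ on $\nabla_s$, which gives the last claim. Finally, let $\langle\lambda,\beta^\vee\rangle=1$. There is a rank two bundle on $G/P$ whose pullback to $G/B$ has subbundle $\cL_\lambda$ and quotient $\cL_{s\lambda}$. The diagonal is the zero locus of the induced map from $\cL_\lambda$ on the second factor to $\cL_{s\lambda}$ on the first. So $\Delta_s\cong\cL_{-s\lambda}\nabla_s\cL_\lambda$, and we conclude by Lemma \ref{lem_inv}.
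\end{proof}

\subsection{Stalks}
The \emph{height} of a weight is its pairing with the sum of the positive coroots. For $w\in\Wf$ consider the $T\times\TT$-equivariant map
\[
\iota_w\colon\hh\to Z,\qquad h\mapsto\big((h,B),(h,wB)\big).
\]

\begin{dfn}
An object $\cF\in\cC$ is \emph{nonnegative} if, for all $w$, the $T$-weights in the cohomology of $\iota_w^*\cF$ have height $\ge0$. Its \emph{stalk} $\cF_w$ is the part of $\iota_w^*\cF$ of $T$-weight zero, a complex of graded $R$-modules.
\end{dfn}

We will use the following form of Nakayama's lemma. Let $A$ be a Koszul dg algebra over a polynomial ring over $R$, with an action of $T\times\TT$. Assume that its finitely many generators over $R$ have nonzero heights, all of the same sign.

\begin{lem}\label{lem_nak}
Let $M$ be an equivariant dg $A$-module, bounded above, with finitely generated cohomology groups, such that $M\otimes_AR$ has heights $\ge0$. Let $L$ be a bounded equivariant dg $A$-module.
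\begin{enumerate}
\item If $L$ has heights $>0$, so does $M\otimes_AL$.
\item If $L$ has heights $<0$, then $\RHom_A(M,L)^T=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a semifree resolution of $M$, bounded above, with finitely many homogeneous generators in each cohomological degree. By the assumption on signs, sorting the generators by height gives a filtration by dg submodules. It is finite in each cohomological degree. Its graded pieces are $A\otimes_RM_j$, where $M_j$ is the part of height $j$ of $M\otimes_AR$. For $j<0$ the complex $M_j$ is acyclic, free and bounded above, hence contractible. For $j\geq0$ both claims are clear for $A\otimes_RM_j$.
\end{proof}

\begin{pro}\label{pro_stalk}
\begin{enumerate}
\item The unit is nonnegative, with $\un_1=R$ and $\un_w=0$ for $w\ne1$.
\item For nonnegative $\cF$ we have $\Hom(\cF,\un)\cong\Hom_R(\cF_1,R)$, naturally in $\cF$. The right side is taken in the derived category of graded $R$-modules.
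\item If $\cF$ is nonnegative and $s\in\Sf$, then $\cF\cB_s$ is nonnegative. For $w<ws$ we have $(\cF\Delta_s)_w\cong\cF_{ws}(-q_s)$, naturally in $\cF$.
\end{enumerate}
\end{pro}
\begin{proof}
Let $U$ and $U^-$ be the unipotent radicals of $B$ and of its opposite.

(\textit{i}) The pullback of $\un$ to $\hh\times_VX$ is the structure sheaf of the section $\iota_1$. Over the big cell, $\hh\times_VX$ is the spectrum of the Koszul algebra $A=R\otimes\cO(U^-)\otimes\Lambda((V/V^+)^*)$, whose generators have positive heights. So $\iota_1^*\un=R\otimes_AR$, and the bar complex gives the claim.

(\textit{ii}) Let $M$ be the pullback of $\cF$ along the diagonal. By adjunction $\RHom(\cF,\un)=\RHom(M,\cO)$ on the stack $V^+/(B\times\TT)$. By descent along $V^+/T\to V^+/B$, this is the totalization of the $T\times\TT$-equivariant complexes $\RHom(M,\cO)$ on the spaces $U^p\times V^+$. The functions on $U^p\times V^+$ are generated over $R$ in negative heights. By Lemma \ref{lem_nak}(\textit{ii}), applied to the ideal of $\hh$, restriction to $\hh$ identifies each term with $\RHom_R(\cF_1,R)$. So the cosimplicial object is constant.

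(\textit{iii}) Let $w<ws$, and let $C=\hh\times_{X_s}X$, for the map $h\mapsto(h,wP)$. This is the derived zero locus of a section of $\cN$ on $\hh\times wP/B$. It maps to $Z$, and it contains the two sections $\iota_w$ and $\iota_{ws}$. By base change
\[
\iota_w^*(\cF\cB_s)=R\Gamma(C,\cF)=\iota_{ws}^*(\cF\cB_s),
\]
and $\epsilon$ acts by restriction to the corresponding section.

The standard charts of the projective line around $wB$ and $wsB$ give Koszul algebras $A=R[z]\otimes\Lambda(\zeta)$ and $A'=R[z']\otimes\Lambda(\zeta')$. Here $z$ has weight $w\beta_s$, which is positive. The symbol $\zeta$ stands for one generator of weight $w\beta_s$, or for two of weight $w\beta_s/2$. The weights of $z'$ and $\zeta'$ are the opposite ones. Let $M$ and $M'$ be the restrictions of $\cF$ to the charts. The local cohomology triangle for $z'=0$ is
\[
M'\otimes_{A'}L\to R\Gamma(C,\cF)\to M,\qquad L=\big(A'[z'^{-1}]/A'\big)[-1].
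\]
By Lemma \ref{lem_nak}(\textit{i}), the fiber of $M\to\iota_w^*\cF$ has heights $>0$.

The module $L$ has heights $\ge0$. Its part $L_0$ of height zero is free over $R$ on the product of the $\zeta'$ divided by $z'$. This is a dg submodule killed by $z'$ and $\zeta'$. It is $R\langle-q_s\rangle$ if $s$ is ordinary and $R\langle-q_s\rangle[1]$ if $s$ is special, so it is always $R(-q_s)$. By Lemma \ref{lem_nak}(\textit{i}) for $L/L_0$, the cone of
\[
\iota_{ws}^*\cF(-q_s)=M'\otimes_{A'}L_0\to M'\otimes_{A'}L
\]
has heights $>0$. Hence $R\Gamma(C,\cF)$ has heights $\geq0$, and in weight zero the fiber of its map to $\iota_w^*\cF$ is $\cF_{ws}(-q_s)$.
\end{proof}

A \emph{finite braid} is a product of objects $\Delta_s^{\pm1}$ with $s\in\Sf$. Nonnegative objects are closed under shifts and cones, so finite braids are nonnegative.

\begin{cor}\label{cor_fin}
The $\Delta_s$ with $s\in\Sf$ satisfy the braid relations. We have $\HomG(\un,\un)=R$, and condition (ii) of Theorem \ref{thm_rec} holds for $w\in\Wf$. If $g$ is a finite braid and $\lambda$ has positive height, then $\HomG(\cL_\lambda g,\un[i])=0$ for all $i$.
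\end{cor}
\begin{proof}
Let $\uw$ be a reduced word for $w\in\Wf$. For nonnegative $\cF$ the proposition gives natural isomorphisms
\[
\Hom(\cF,\Delta_{\uw}^{-1})\cong\Hom(\cF\Delta_{\uw},\un)\cong\Hom_R\big(\cF_{w^{-1}}(-q_w),R\big).
\]
The right side depends only on $w$. By Yoneda's lemma among nonnegative objects, so does $\Delta_{\uw}^{-1}$. Taking for $\cF$ the shifts of $\un$ gives the second claim, as $\sigma$ vanishes on the degrees of $R$. For the third, $\iota_w^*(\cL_\lambda g)=\kk_\lambda\otimes\iota_w^*g$ has heights $>0$.
\end{proof}

\subsection{The affine reflection}
Put $\theta_\lambda=\cL_\lambda(-\chi(\lambda))$. For ordinary $s$ we have $\chi(\beta_s)=q_s$. So by Lemma \ref{lem_rank1}, in the group of isomorphism classes of invertible objects,
\begin{equation}\label{eq_bern}
\begin{aligned}
\theta_\lambda\theta_\mu&=\theta_{\lambda+\mu},\\
\Delta_s\theta_\lambda&=\theta_\lambda\Delta_s&&\text{if }\langle\lambda,\beta_s^\vee\rangle=0,\\
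\Delta_s\theta_{s\lambda}\Delta_s&=\theta_\lambda&&\text{if }\langle\lambda,\beta_s^\vee\rangle=1\text{ and $s$ is ordinary.}
\end{aligned}
\end{equation}

\begin{pro}\label{pro_aff}
There is an object $\cB_{s_0}\in\cC$, satisfying the one color relations, such that all the $\Delta_s$ with $s\in S$ satisfy the braid relations and $\Delta_{t_\lambda}\cong\theta_\lambda$ for dominant $\lambda\in X^*(T)$.
\end{pro}
\begin{proof}[Proof in the adjoint case]
We work in $\tilde\cC$. The relations \eqref{eq_bern}, for the whole weight lattice, together with the finite braid relations, present the extended affine braid group. In this presentation $\theta_\lambda$ is the positive lift of $t_\lambda$ for dominant $\lambda$ (see \cite[\S3.3]{Mac} or the appendix of \cite{Riche}). So this group maps to the invertible objects of $\tilde\cC$.

As observed in \cite{Riche2}, the lift of $s_0$ is conjugate in that group to the lift of some $s\in\Sf$, say by $g$. Indeed, either $s_0$ lies on a simple bond, or $W$ has type $\tilde C_n$ with $n\ge1$ and an element of length zero exchanges the two ends. Put $\cB_{s_0}=g\cB_sg^{-1}$. It lies in $\cC$, and the fiber of its counit is the image of the lift of $s_0$.

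By Lemma \ref{lem_rank1}, conjugation by $g$ acts on $R$ through the image of $g$ in $\Wf$. This image sends $\beta_s$ to $\pm\vartheta$. So the one color relations hold with root and coroot $\pm(\alpha_\vartheta,\alpha_\vartheta^\vee)$. If necessary we correct the sign by negating $\eta$ and $\sm$.
\end{proof}

In the exotic case $s_0$ is conjugate to no finite reflection, and a new kernel is needed.

\begin{proof}[Proof in the exotic case]
Let $s=s_n$ and $\cL=\cL_{e_n}$. The components of weight $e_n$ in the two copies of $\kk^{2n}$ are sections $a$ of $\cL\langle\da\rangle$ and $b$ of $\cL\langle\db\rangle$ on $X$. Let $z$ be the equation of the diagonal in $\mathbb P$.

We first describe $\nabla_s$. The object $\cB_s$ is the Koszul complex of $(za,zb)$ on $\mathbb P$. It has $H^0=\cO/(za,zb)$ and $H^{-2}=0$. The sheaf $H^{-1}$ is generated by the syzygy $(b,-a)$, and is isomorphic to $\un\langle-q_s\rangle$. The dot $\eta\colon\un\langle-q_s\rangle[1]\to\cB_s$ is nonzero, so it is an isomorphism onto $H^{-1}$. Therefore $\nabla_s=\cO/(za,zb)$.

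Let $i\colon X'\to X$ be the divisor $b=0$. Let $X_s'\subset X_s$ be the subbundle where the components of weights $\pm e_n$ in the second copy vanish. The map $\pi'\colon X'\to X'_s$ is the blow-up of the locus where those in the first copy also vanish, and its exceptional divisor is $a=0$. So the relative dualizing complexes are
\[
\omega_{\pi'}=\cL\langle\da\rangle=\cL(\da),\qquad\omega_i=\cL\langle\db\rangle[-1]=\cL(\db).
\]
The kernel $\Phi=\pi'_*i^*$ has left adjoint $\Phi^L=i_*(\omega_i\otimes\pi'^*)$ and right adjoint $i_*\pi'^!=\Phi^L(\da-\db)$. As for any divisor, the unit and counit form a triangle
\[
\id\to i^*i_*(\omega_i\otimes-)\to\omega_i\otimes-.
\]
As for any blow-up with smooth center, $\id\to\pi'_*\pi'^*$ and $\pi'_*\pi'^!\to\id$ are isomorphisms. So \eqref{eq_frob} is a triangle, and $\cB'=\Phi^L\Phi$ satisfies (O1) and (O3) with parameter $q_{s_0}=\da-\db$. It also satisfies (O2): the ring $\HomG(\un,\un)=R$ vanishes in degree $\da-\db$, and it is pulled back from $X'_s$.

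Explicitly, $X'\times_{X'_s}X'$ is the classical subscheme $b=za=0$ of $\mathbb P$, and $\cB'=\cL(\db)\cdot\cO/(b,za)$. Consider the exact sequence
\[
0\to\cO/(z)\xrightarrow{\ b\ }\cL\langle\db\rangle\cdot\cO/(za,zb)\to\cL\langle\db\rangle\cdot\cO/(b,za)\to0.
\]
It does not split, since the middle term is cyclic at the points where $z=a=b=0$. So its connecting map is a nonzero element of $\Hom(\cB',\un)=\mathrm{End}(\Phi)$. This space is $\kk$, because the kernel $\Phi$ is the structure sheaf of $X'$. The connecting map is thus a nonzero multiple of $\epsilon$. Hence the fiber of $\epsilon$ is
\[
\Delta'\cong\cL(\db)\nabla_s\cong\cL(-\da)\Delta_s^{-1}=\theta_{e_n}\Delta_s^{-1}.
\]

Write $\Delta_j$ for $\Delta_{s_j}$, and put $\cB_{s_0}=g\cB'g^{-1}$ with $g=\Delta_1\cdots\Delta_{n-1}$. It satisfies the one color relations. By \eqref{eq_bern},
\begin{equation}\label{eq_Y}
\theta_{e_1}=\Delta_0\,\Delta_1\cdots\Delta_n\cdots\Delta_1,\qquad\theta_{e_{j+1}}=\Delta_j^{-1}\theta_{e_j}\Delta_j^{-1}.
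\end{equation}
Let $n\ge2$ and $u=\Delta_2\cdots\Delta_n\cdots\Delta_2$. For $j\geq2$, the element $\Delta_j$ commutes with $\theta_{e_1}$, and with $\Delta_1u\Delta_1$ by the finite braid relations. So it commutes with $\Delta_0$. Also $u$ commutes with $\Delta_1u\Delta_1$, which says that $\Delta_1$ commutes with $u\Delta_1u$. Now \eqref{eq_Y} gives
\[
\theta_{e_1+e_2}=\Delta_0\Delta_1\Delta_0\cdot u\Delta_1u,
\]
and the left side commutes with $\Delta_1$. Hence so does $\Delta_0\Delta_1\Delta_0$, which is the last braid relation. Finally, \eqref{eq_Y} are the standard formulas for the lattice in the braid group of type $\tilde C_n$. So $\Delta_{t_\lambda}\cong\theta_\lambda$ for dominant $\lambda$.
\end{proof}

\subsection{The equivalence}
We are ready for the main result.

\begin{thm}\label{thm_main}
In the adjoint and in the exotic case there is an exact monoidal equivalence $\Kb(\D)\simeq\DC^{G\times\TT}(Z)$ with
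\[
\un(\gamma)\mapsto\un\langle\gamma\rangle[\sigma(\gamma)],\qquad B_s\mapsto\cO_{X\times_{X_s}X}\ \ (s\in\Sf),\qquad\Theta_\lambda\mapsto\cL_\lambda.
\]
\end{thm}
\begin{proof}
To apply Theorem \ref{thm_rec}, we still need its condition (\textit{ii}) for $w\notin\Wf$. As for the exceptional collection of \cite{Bez2}, we reduce to a dominant weight. We have $w\in\Wf t_\lambda\Wf$ with $\lambda$ dominant and nonzero, so $\Delta_w\cong g\theta_\lambda g'$ with $g,g'$ finite braids. Conjugating by $g$ and using Corollary \ref{cor_fin}, we get
\[
\HomG(\Delta_w,\un[i])\cong\HomG(\theta_\lambda g'g,\un[i])=0.
\]
So we have a fully faithful monoidal functor, and it has the stated values by Proposition \ref{pro_aff}. Its image is thick, because $\Kb(\D)$ is idempotent complete. It remains to show that the objects $\cL_\lambda\cB_{\uw}\langle\gamma\rangle$ generate $\cC$ as a thick subcategory.

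For $w\in\Wf$, let $Z(w)$ be the reduced preimage in $Z$ of the $G$-orbit of $(B,wB)$. Then
\[
Z(w)=G\times^{B\cap wBw^{-1}}(V^+\cap wV^+).
\]
Let $\uw=s_1\cdots s_l$ be reduced, and $w_j=s_1\cdots s_j$. The object $\cB_{\uw}$ is the direct image of the structure sheaf of $X\times_{X_{s_1}}X\times\dots\times_{X_{s_l}}X$. It is supported over the closure of the orbit. Over $(B,wB)$ the intermediate flags are the $w_jB$. The $j$-th fiber product then imposes the vanishing of the projection
\[
V^+\cap w_{j-1}V^+\to w_{j-1}V^{s_j}/w_jV^+.
\]
This projection is onto, since the weights of its target are positive multiples of $w_{j-1}\beta_{s_j}>0$. Its kernel is $V^+\cap w_jV^+$. So, away from the smaller orbits, $\cB_{\uw}$ is the structure sheaf of $Z(w)$.

Next, the line bundles $\cL_\lambda\langle\gamma\rangle$ generate $\DC^{G\times\TT}(Z(w))$. To see this, view an object as an equivariant complex $M$ on $V^+\cap wV^+$, graded by dilations, and let $N$ be its part of lowest degree. The derived fiber of $M$ at the origin is bounded and occupies finitely many degrees. That of the cone of $\cO\otimes N\to M$ occupies one degree fewer. Finally, the cohomology of $N$ is filtered by weight spaces, which are finitely generated over $\kk$.

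Now argue by induction on closed unions $Y$ of strata, with $Z(w)$ open in $Y$. Restriction to the complement of $Y\setminus Z(w)$ is the Verdier quotient of $\cC$ by the objects supported on $Y\setminus Z(w)$. In this quotient, an object supported on $Y$ is an iterated extension of shifted sheaves on $Z(w)$. So it lies in the thick subcategory generated by the $\cL_\lambda\cB_{\uw}\langle\gamma\rangle$. This completes the induction.
\end{proof}

\begin{rmk}
By Lemma \ref{lem_free}, $\HomG(\nabla_x,\nabla_y[i])$ vanishes unless $y\le x$, and for $x=y$ it is $R$ in degree $i=0$. So the classes of the $\nabla_x$ form a $\ZZ[\Gamma]$-basis of the Grothendieck ring. By \eqref{eq_split} and the braid relations, this ring is the Hecke algebra of $W$, with generators $[\Delta_s]$ and parameters $[\un(-q_s)]$.
\end{rmk}

The following gives the lattice part and the center in Bernstein's presentation. For equal parameters, central objects of this kind were constructed by Gaitsgory with nearby cycles \cite{Gai}, and their filtrations were found in \cite{AB}.

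\begin{cor}\label{cor_central}
The thick subcategory generated by the $\Theta_\lambda(\gamma)$ is the category of complexes on $Z$ supported on the diagonal. There is a monoidal functor from $G$-modules $E$, free of finite rank over $\kk$, to the Drinfeld center of $\Kb(\D)$. The image of $E$ has a filtration with graded pieces $E_\lambda\otimes\Theta_\lambda$.
\end{cor}
\begin{proof}
The first claim is the case $w=1$ of the argument above. For the second take $E\otimes\un$. It is central because composition of kernels is linear over the representations of $G$. The filtration comes from that of $E$ as a $B$-module.
\end{proof}

\section{The antispherical category}

\subsection{Generalities}
Let $I=\Sf$, and call a word starting in $I$ an \emph{$I$-word}. Following \cite{RW}, divide $\D_{\mathrm{BS}}$ by the left action of $\hh^*$ and by the morphisms factoring through $I$-words. Let $\Da$ be the envelope of the quotient under shifts, sums and summands. It is a right $\D$-module. Let ${}^I\Theta_\lambda$ be the image of $\Theta_\lambda$ in $\Kb(\Da)$. From now on we identify $\Kb(\D)$ with $\cC$.

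On the geometric side, let $X_0=\{0\}\times_VX$. This is $G/B$ with the exterior algebra on the bundle $(V/V^+)^*$, placed in degree $-1$, as structure sheaf. The category $\cC$ acts on $\DC^{\tilde G\times\TT}(X_0)$ on the right. Let $\cE$ be the line bundle $\cL_\rho$ on $G/B\subset X_0$, where $\rho$ is the half sum of the positive roots. It has degree $-1$ on each line $P/B$, so $\cE\cB_s=0$ for $s\in I$. In particular, finite braids act on $\cE$ by shifts. Since $\hh^*$ kills $\cE$, the functor $N\mapsto\cE N$ on $\D$ factors through $\Da$.

By the Koszul resolution, the sheaf $\mathcal{E}xt^{2j}_{X_0}(\cO_{G/B},\cO_{G/B})$ is the bundle attached to $S^j(V/V^+)$, and the odd ones vanish. Dilations separate the different $j$. So, with invariants taken under $B\times\TT$,
\begin{equation}\label{eq_ext}
\Hom\big(\cE\cL_\lambda,\cE\cL_\mu\langle\gamma\rangle[i]\big)=\bigoplus_{j\ge0}H^{i-2j}\big(B\times\TT,\,S^j(V/V^+)\otimes\kk_{\mu-\lambda}\langle\gamma\rangle\big).
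\end{equation}
The weights of $V/V^+$ and the nonzero weights of $\cO(U)$ have negative height. By the Hochschild complex, \eqref{eq_ext} vanishes if $\mu-\lambda$ has negative height. For $\mu=\lambda$ it is $\kk$ when $\gamma=0$ and $i=0$, and zero otherwise.

\subsection{Extension groups}

\begin{thm}\label{thm_anti}
The functor $N\mapsto\cE N$ induces a fully faithful functor on $\Kb(\Da)$. In particular
\[
\Hom\big({}^I\Theta_\lambda,{}^I\Theta_\mu(\gamma)[i]\big)\cong\bigoplus_{j\ge0}H^{i+\sigma(\gamma)-2j}\big(B\times\TT,\,S^j(V/V^+)\otimes\kk_{\mu-\lambda}\langle\gamma\rangle\big).
\]
\end{thm}

Before the proof, we compare this with the known case of rank one.

\begin{exa}
Let $G=\mathrm{PGL}_2$, with positive root $\beta$. Summing over $\gamma$, the extensions of degree $i$ from ${}^I\Theta_{-n\beta}$ to $\un$ are
\[
\bigoplus_{m=0}^nH^{i-2(n-m)}(B,\kk_{m\beta}).
\]
The normalized Hochschild complex for $H^\bullet(B,\kk_{m\beta})$ has a basis indexed by the compositions of $m$, and its differential splits a part in two with a binomial coefficient. Up to signs and a shift, this is the complex $B_m$ of \cite[\S5]{Mal} for the standard Cartan matrix.

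In characteristic $2$, the cohomology of $U$ is a polynomial ring on classes of degree $1$, one for each power of $2$. So the sum over $n$ has the size of a polynomial ring with a generator of degree $2$ for $n=1$, and generators of degree $1$ for $n=1,2,4,\dots$. The exotic case of rank one has the same Cartan matrix, and it gives the same answer in a different way. There $\beta=2e_1$, so $U$ accounts only for $n=2,4,\dots$. The two generators for $n=1$ come from $V/V^+$, and $\sigma$ moves one of them to degree $1$.
\end{exa}

\begin{proof}[Proof of Theorem \ref{thm_anti}]
For a $\nabla$-filtered object $N$, let $Q(N)$ be the quotient of $\HomG(\un,N)$ by the left action of $\hh^*$ and by the maps factoring through $I$-words. By Lemma \ref{lem_free}, every functor $\HomG(\cB_{\uw},-)$ is exact on $\nabla$-filtered objects. Hence $Q$ is right exact. Call $N$ \emph{good} if
\[
Q(N)\xrightarrow{\ \sim\ }\HomG(\cE,\cE N)\qquad\text{and}\qquad\HomG(\cE,\cE N[i])=0\ \text{ for }i\ne0.
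\]
By a diagram chase, extensions of good objects are good. By adjunction and the universal property of $\Kb$, it is enough to show that every $\cB_{\uw}$ is good. There are two sources of good objects.

First, $\nabla_x$ is good if $x$ is minimal in $\Wf x$. For $x=1$, the module $Q(\un)$ is a quotient of $\kk$ which surjects onto $\HomG(\cE,\cE)=\kk$. For $x\ne1$ we have $Q(\nabla_x)=0$. Moreover $\nabla_x$ is a shift of $g\cL_{-\lambda}g'$, with $g,g'$ finite braids and $\lambda$ dominant and nonzero. So all the groups $\HomG(\cE,\cE\nabla_x[i])$ vanish by \eqref{eq_ext}.

Second, $\cB_tN$ is good for $t\in I$ and $N$ a $\nabla$-filtered object. Indeed $\cE\cB_t=0$, and by adjunction every map $\un\to\cB_tN$ factors through a shift of $\cB_t\cB_t$.

We claim that iterated extensions of grading shifts of these objects are stable under right multiplication by each $\cB_s$. This is clear for the second kind. Let $x$ be minimal. If $xs$ is minimal too, use \eqref{eq_tri}. Otherwise $xs=tx>x$ with $t\in I$, so that $\nabla_x\nabla_s\nabla_x^{-1}\cong\nabla_t$. By Lemma \ref{lem_free}, the $\kk$-module $\Hom(\nabla_s,\un(-q_s)[1])$ is free of rank one, and $\cB_s$ is the fiber of a generator. The same holds for $t$, and $q_s=q_t$. Hence $\nabla_x\cB_s\cong\cB_t\nabla_x$, which is of the second kind.

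So all the $\cB_{\uw}$ are good. The formula now follows from Theorem \ref{thm_main} and \eqref{eq_ext}.
\end{proof}

\end{document}
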